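\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\diag}{diag}
\def\ad{\mathrm{ad}}
\def\Fr{\mathrm{Fr}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\CC{\mathbb{C}}
\def\TT{\mathbb{T}}
\def\Om{\mathcal{O}}
\def\m{\mathfrak{m}}
\def\bq{\mathbf{q}}
\def\bl{\mathbf{l}}
\def\bn{\mathbf{n}}
\def\bQ{\mathbf{Q}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\begin{document}
\title[Kolyvagin's conjecture on Cartan non-split curves]{Kolyvagin's conjecture for Heegner points on Cartan non-split curves}
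\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cartan curves, Heegner points, Kolyvagin's conjecture}
\subjclass[2020]{Primary: 11G05, Secondary: 11G18, 11R23}

\begin{abstract}
Let $E/\QQ$ be an elliptic curve without complex multiplication, with root number $-1$ over an imaginary quadratic field $K$. The Heegner systems that Kohen and Pacetti built on Cartan non-split curves control the arithmetic of $E/K$ when their bottom point has infinite order. We prove that these systems, and their analogues for an arbitrary pair $(E,K)$, satisfy Kolyvagin's non-vanishing conjecture at all but finitely many primes $p$, whatever the rank. More precisely, let $p\ge5$ have surjective mod $p$ representation. For every reduction type of $E$ at $p$ and every decomposition type of $p$ in $K$, we show that Kolyvagin's conjecture is equivalent to Kato's main conjecture at the trivial character for $E$ and its twist by $K$.
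\end{abstract}
\maketitle

\section*{Introduction}
Take an elliptic curve $E/\QQ$ of conductor $N$ and an imaginary quadratic field $K$, of discriminant $d_K$, over which $E$ has root number $-1$. Suppose that $N=N_0^2m$, where $N_0$ is a product of distinct odd inert primes and the primes dividing $m$ split. Under this Cartan-Heegner hypothesis, Kohen and Pacetti \cite{KP} obtained a Heegner system $\{P_n\}$ from a Cartan non-split curve. Their Theorem 3.6 says that if the trace $P_K$ of $P_1$ has infinite order, then $E(K)$ has rank one and the Shafarevich-Tate group is finite. The construction and the theorem are available for more general conductors (see \cite{Nek07,CST,CCL,LRV}), but the theorem is silent when $P_K$ is torsion, and so whenever the rank exceeds one.

Kolyvagin \cite{Kol} conjectured that the cohomology classes derived from the points $P_n$ at a prime $p$ never all vanish, and showed that they would then compute Selmer coranks. The first general result is due to W.~Zhang \cite{Zha}. Its hypotheses were relaxed by Skinner and Zhang \cite{SZ}, Sweeting \cite{Swe}, Burungale, Castella, Grossi and Skinner \cite{BCGS}, Castella and Sano \cite{CS}, Kim \cite{Kim26}, and Lei and Zhao \cite{LZ}. To our knowledge, these proofs ask that no inert prime divide $N$ twice, which excludes every Cartan non-split curve, and that $E$ be semistable at $p$. For related work at potentially ordinary primes see \cite{LN}.

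In this article we impose no Heegner hypothesis. Let $p\ge 5$ be a prime with surjective mod $p$ representation. We prove that Kolyvagin's conjecture for $(E,K,p)$ holds if and only if Kato's cyclotomic main conjecture holds at the trivial character for $E$ and for its twist $E^K$ (Theorem~\ref{thm:main}). The prime $p$ may be additive, and it may be inert or ramified in $K$. We deduce Kolyvagin's conjecture for every such $p$ not dividing $Nd_K$, and for many that do divide it, Cartan primes included (Theorem~\ref{thm:cases}). By Serre's theorem this covers all but finitely many primes for every curve without complex multiplication. Even on $X_0(N)$ this removes the prime of multiplicative reduction that \cite{Swe} requires when $p$ is supersingular.

This is not yet the whole conjecture. We do not treat $p=2,3$ or small Galois image. At the primes dividing $Nd_K$ that Theorem~\ref{thm:cases} leaves out, we obtain only the equivalence. Outside the good ordinary case, Theorem~\ref{thm:cases} quotes main conjectures from the preprints \cite{Wan,FW}; Theorem~\ref{thm:main} does not use them.

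The argument follows Zhang's induction through the reciprocity laws of Bertolini and Darmon \cite{BD}. From Sweeting we take the use of ultrafilters, and the idea of controlling an adjoint Selmer group in order to find newforms congruent to $E$ modulo high powers of $p$. These authors conclude by quoting the Birch and Swinnerton-Dyer formula for those newforms. We instead compare Kato's Euler system for the newforms with the one for $E$, and evaluate their central values up to a bounded error by an argument that does not depend on the reduction type. Twisting by characters close to $1$ is an idea of \cite{BCGS}, and the Heegner and Kato systems were compared under main conjectures by Kim \cite{Kim24}.

The first section defines the Heegner systems and states the theorems. The second contains the Galois cohomology. In the third we raise the level and construct the newforms, and in the fourth we compute their central values in two ways. The fifth section compares the two answers, and the last one gives examples.

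\section{Heegner systems}
\noindent{\bf Notations and conventions:} the root number of $E/K$ is always $-1$, the newform of $E$ is $f$, and the character of $K$ is $\eta$. We fix a prime $p\ge5$ such that $G_\QQ\to\mathrm{Aut}(E[p])$ is onto, and an isomorphism $\CC\cong\overline{\QQ}_p$. The valuation $v$ satisfies $v(p)=1$. Let $S$ be the set of primes dividing $pNd_K$, and put $T=T_pE$ and $V=T\otimes\QQ_p$. The image of $G_{K(\mu_{p^\infty})}$ in $\mathrm{Aut}(T)$ is $\SL_2(\ZZ_p)$. We put $\eta^+=1$ and $\eta^-=\eta$. For a sign $s$, we write $E^s,T^s,V^s$ for the twists by $\eta^s$, and $r^s$ for the corank of the $p^\infty$-Selmer group of $E^s/\QQ$.

\subsection{Definition}\label{sec:def}
By the theorem of Tunnell and Saito, there is a unique indefinite quaternion algebra $B\supset K$ such that $f$ transfers to a representation $\pi$ of $B^\times$ with a non-zero $K_w^\times$-invariant functional at every prime $w$. Let $R\subset B$ be an order of reduced discriminant $N$ containing $\Om_K$. Consider the vectors of $\pi$ fixed by $K_w^\times$ at the non-split primes $w\mid N$, and by $R_w^\times$ at all other primes. They form a line, the \emph{test line} (\cite{CST}, Definitions 1.3 and 1.4 and Proposition 3.7).

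At primes of the first kind, let $U_w\subset B_w^\times$ be an open subgroup, compact modulo the centre, which contains $K_w^\times$ and fixes the test line. At the others let $U_w=\QQ_w^\times R_w^\times$. Let $X$ be the Shimura curve of level $U=\prod U_w$. Fix a non-constant map $\Phi:X\to E$ over $\QQ$ which kills a multiple of the Hodge class (on a modular curve, of the divisor of cusps).

Let $z$ be the point of the upper half-plane fixed by $K^\times$. If $n$ is a product of distinct inert primes outside $S$, let $b_n$ be the idele of $B$ equal to $\diag(\ell,1)\in R_\ell\cong M_2(\ZZ_\ell)$ at each $\ell\mid n$, and to $1$ elsewhere. The point $x_n=[z,b_n]$ is defined over the ring class field $K_n$, and we put $P_n=\Phi(x_n)$. Under the Cartan-Heegner hypothesis we may take for $X$ the Cartan non-split curve, and then $\{P_n\}$ is the Heegner system of \cite{KP}.

We say that $n$ has \emph{depth} $k$ if $p^k$ divides $\ell+1$ and $a_\ell$ for all $\ell\mid n$. Let $\sigma_\ell$ generate $(\Om_K/\ell)^\times/\FF_\ell^\times$, which acts on $K_n$ by class field theory. Put
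\[
D_n=\sum_{t}t\prod_{\ell\mid n}\sum_{j=1}^{\ell}j\sigma_\ell^j,
\]
where $t$ runs over lifts of the elements of $\Gal(K_1/K)$. If $n$ has depth $k$, the Kummer class of $D_nP_n$ descends to a unique class $c_k(n)\in H^1(K,T/p^k)$.

\begin{definition}
\emph{Kolyvagin's conjecture} for $(E,K,p)$ asserts that some $c_k(n)$ is non-zero. The \emph{order} $\nu$ is the least $r$ with the following property: for some $k$, there are integers $n$ with $r$ prime factors and arbitrarily large depth such that $c_k(n)\neq0$.
\end{definition}

Thus $\nu=0$ exactly when $P_K$ has infinite order.

\subsection{Kato's main conjecture}\label{sec:kato}
Let $\Gamma$ be the Galois group of the cyclotomic $\ZZ_p$-extension of $\QQ$, let $\Lambda=\ZZ_p[[\Gamma]]$, and let $\one$ be the trivial character. Let $h$ be a newform of weight two and trivial character, with coefficients in $\ZZ_p$ and surjective residual representation, and let $T_h$ be its self-dual Galois lattice. Let $\Sigma$ be a finite set containing $p$ and the bad primes, and put $\mathbf H^j=H^j(G_{\QQ,\Sigma},T_h\otimes\Lambda)$.

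The module $\mathbf H^1$ is free of rank one and $\mathbf H^2$ is torsion (\cite{Kat}, Theorem 12.4). For $z\in\mathbf H^1[1/p]$, let $u(z)$ be the coordinate of $z$ in a basis of $\mathbf H^1$, divided by a characteristic power series of $\mathbf H^2$. Kato's zeta element $z_{h,\Sigma}\ne0$ is characterized, up to a scalar, by the fact that its dual exponentials are the values $L_\Sigma(h,\chi,1)$, for $\chi$ of finite order on $\Gamma$, divided by a period. Put $u_h=u(z_{h,\Sigma})$. Enlarging $\Sigma$ multiplies numerator and denominator by the same Euler factors, so it changes $u_h$ by a unit of $\Lambda$.

By Theorem 12.5(3) of \cite{Kat} we have $u_h\in\Lambda[1/p]$. (The local term in that theorem does not occur on the $\ZZ_p$-extension when $p\geq5$.) The main conjecture predicts that $u_h$ is a unit of $\Lambda[1/p]$. Its localization at the trivial character is the statement $u_h(\one)\neq0$.

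\subsection{Statement of the results}
\begin{thm}\label{thm:main}
The following are equivalent:
\begin{enumerate}
\item Kolyvagin's conjecture holds for $(E,K,p)$.
\item $u_{E^+}(\one)\neq0$ and $u_{E^-}(\one)\neq0$.
\end{enumerate}
When they hold, $\max(r^+,r^-)=\nu+1$, and the larger of the two spaces $H^1_f(\QQ,V^\pm)$ is spanned by limits of Kolyvagin classes with $\nu$ prime factors.
\end{thm}

\begin{thm}\label{thm:cases}
The conditions of Theorem~\ref{thm:main} hold in each of the following cases.
\begin{enumerate}
\item[(a)] $p\nmid Nd_K$.
\item[(b)] The semisimplification of $E[p]|_{G_{\QQ_p}}$ is not a twist of $\FF_p\oplus\mu_p$, and each of $E^+$, $E^-$ has a prime $q\ne p$ of non-split multiplicative reduction at which its $p$-torsion is ramified.
\end{enumerate}
\end{thm}

\section{Patched Selmer groups}
\subsection{Definition}
We use the formalism of \cite{Swe}, Section 2. Fix a non-principal ultrafilter on the positive integers $i$. Limits, the words ``almost all'' and the symbol $O(1)$ refer to it. The letter $C$ denotes constants independent of $i$.

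An \emph{ultraprime} is a sequence $\bq=(q_i)$ of inert primes outside $S$, with Frobenius elements whose action on $T$ tends to a conjugate of $\eps\diag(a,1)$, where $\eps=\pm1$. Then $q_i\to a$ in $\ZZ_p$. We use two kinds. A \emph{Kolyvagin} ultraprime has $a=-1$. An \emph{admissible} ultraprime, of \emph{sign} $\eps$, has $a^2\not\equiv1\bmod p$ and $a$ not a root of unity. Finite sets $\bn=(n_i)$ of ultraprimes are written as products.

Let $W$ be one of $V^+$, $V^-$, $\ad=\mathrm{End}^0(V)$, $\ad(1)$, with its standard lattice $A$. A \emph{patched class} is a sequence $c_i\in H^1(G_{\QQ,S\cup n_i},A/p^{k_i})$, for some $\bn$ and some $k_i\to\infty$. Two sequences are identified if, for each $k$, they agree modulo $p^k$ for almost all $i$. Since $H^0(\QQ,A/p)=0$, the group of patched classes is torsion free, and we tensor it with $\QQ_p$. Local groups are defined in the same way; at the primes of $S$ they are the usual ones. For fixed $\bn$ and $k$ all the groups involved have bounded order, so Poitou-Tate duality and the Greenberg-Wiles formula pass to the limit.

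The local group at $\bq$ is the sum of an \emph{unramified part} and a \emph{ramified part}. They come from the eigenspaces of Frobenius on $W$ for the eigenvalues $1$ and $a$, and have the dimensions of those eigenspaces. For $V^s$ both parts are lines if $\bq$ is Kolyvagin or admissible of sign $s$, and both vanish otherwise. For $\ad$ and $\ad(1)$ at an admissible $\bq$ both are lines, and the two ramified lines annihilate each other.

Let $\Sel(\bn,W)$ be the space of patched classes which lie in $H^1_f$ at the primes of $S$, lie in the ramified part at $\bn$, and are unramified elsewhere. We write $\Sel^s(\bn)=\Sel(\bn,V^s)$ and $r^s(\bn)$ for its dimension, so that $r^s(1)=r^s$. For $W=V^\pm$ or $\ad$, purity gives
\begin{equation}\label{eq:pure}
H^1_f(\QQ_w,W)=H^1(\QQ_w,W)\quad(w\ne p),\qquad H^1_f(\QQ_p,W)=H^1_g(\QQ_p,W).
\end{equation}

\begin{lemma}\label{lem:parity}
Let $\bq\nmid\bn$ be Kolyvagin, or admissible of sign $s$. Then $\loc_\bq$ is non-zero on exactly one of $\Sel^s(\bn)$ and $\Sel^s(\bn\bq)$, and the other one is its kernel. In particular $r^s(\bn\bq)=r^s(\bn)\pm1$.
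\end{lemma}
\begin{proof}
The local group is a plane with a non-degenerate symmetric form, and its only isotropic lines are the unramified and the ramified one. By duality, the Selmer group with no condition at $\bq$ maps onto an isotropic line.
\end{proof}

\subsection{Choice of primes}
\begin{lemma}\label{lem:cheb}
Let non-zero patched classes $c_W$ be given for some of the four representations $W$. There is a new Kolyvagin ultraprime, and a new admissible one of either sign, at which each $c_W$ is non-zero provided the local group of $W$ is non-zero. In the admissible case we may instead require that $c_\ad$ vanish there, keeping the other conditions.
\end{lemma}
\begin{proof}
After scaling, each $c_W$ is a cocycle on the ultrapower $\mathcal G$ of $G_\QQ$, with values in the lattice $A_W$. Let $\mathcal G_0$ be the kernel of the limit map from $\mathcal G$ to $\Delta=\Gal(K(E[p^\infty])/\QQ)$. The groups $H^1(\Delta,A_W/p^k)$ have bounded exponent, since $H^1(\Delta,W)=0$. So no $c_W$ vanishes on $\mathcal G_0$. The image $M$ of $\mathcal G_0$ in $\bigoplus A_W$ is a $\ZZ_p[\Delta]$-module. It is open, because the $W$ are irreducible and pairwise non-isomorphic.

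Choose $\gamma\in G_\QQ\smallsetminus G_K$ acting as $\eps\diag(a,1)$. In the Kolyvagin case take complex conjugation. In the admissible case take for $a$ a topological generator of $\ZZ_p^\times$; this is possible even if $K\subset\QQ(\mu_p)$. For $\tau\in\mathcal G_0$, Chebotarev's theorem applied for each $i$ gives an ultraprime with Frobenius $\tau\gamma$. There $c_W$ localizes to the projection of $c_W(\tau)+c_W(\gamma)$ to $W^{\gamma=1}$. As $M$ is open, we can make these projections non-zero.

For the last claim, first replace $\gamma$ by $\gamma^{p^b}$. This multiplies the projection of $c_\ad(\gamma)$ by $p^b$, so for large $b$ it can be cancelled by an element of $M\cap A_\ad$.
\end{proof}

\begin{prop}\label{prop:Q}
There is a product $\bQ=\bq_1\cdots\bq_m$ of admissible ultraprimes, with $m$ odd and both signs occurring, such that $\Sel^+(\bQ)=\Sel^-(\bQ)=\Sel(\bQ,\ad)=0$.
\end{prop}
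\begin{proof}
Start with one ultraprime of each sign. For the current $\bQ$ put $r=r^+(\bQ)+r^-(\bQ)$ and $d=\dim\Sel(\bQ,\ad)$. The Greenberg-Wiles formula gives $d=\dim\Sel(\bQ,\ad(1))$. If $\loc_\bq$ is non-zero on the latter space, duality shows that $\Sel(\bQ\bq,\ad)$ is the kernel of $\loc_\bq$ on $\Sel(\bQ,\ad)$.

Adding an ultraprime changes $r$ by $\pm1$ and raises $d$ by at most one. By Lemma~\ref{lem:cheb} we can lower $r$ if $r>0$. At the same time we can lower $d$ if $d>0$, or keep it fixed if $d=1$. So we first reach $d\le1$, and then $r=0$ with $d\le1$. If $d=1$, two more steps take $(r,d)$ from $(0,1)$ to $(1,1)$ and then to $(0,0)$. Finally, $r^++r^-$ is odd by the $p$-parity theorem \cite{DD}, so $m$ is odd.
\end{proof}

\subsection{Kolyvagin systems}
Let $\bQ'$ be a product of admissible ultraprimes. A \emph{Kolyvagin system for} $\bQ'$ is a family $\kappa(\bn)^s\in\Sel^s(\bQ'\bn)$, indexed by signs $s$ and products $\bn$ of Kolyvagin ultraprimes, such that for $\bl\nmid\bn$
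\begin{equation}\label{eq:KS}
\loc_\bl\kappa(\bn)^s=0\iff\loc_\bl\kappa(\bn\bl)^{-s}=0.
\end{equation}
The next statement is Kolyvagin's theorem \cite{Kol} in this language.

\begin{prop}\label{prop:kol}
Let $\kappa\neq0$, and let $\kappa(\bn)^s\ne0$ with the number $\nu$ of factors of $\bn$ minimal. Then $r^+(\bQ')+r^-(\bQ')$ is odd, $r^s(\bQ')=\nu+1$ and $r^{-s}(\bQ')\le\nu$. Moreover $\Sel^s(\bQ')$ is spanned by classes $\kappa(\bn')^s$ with $\nu$ factors.
\end{prop}
\begin{proof}
We omit $\bQ'$ from the notation. Suppose that $0\ne y\in\Sel^{-s}(\bn)$, and choose $\bl$ at which $y$ and $\kappa(\bn)^s$ are non-zero. By Lemma~\ref{lem:parity}, $\loc_\bl$ kills $\Sel^{-s}(\bn\bl)$, against \eqref{eq:KS}. So $r^{-s}(\bn)=0$; this did not use minimality. Now choose $\bl$ at which $\kappa(\bn)^s$ is non-zero. Then $\kappa(\bn\bl)^{-s}\neq0$, so $r^s(\bn\bl)=0$ and $r^s(\bn)=1$. Lemma~\ref{lem:parity} gives the parity and the bound for $r^{-s}$.

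By minimality and \eqref{eq:KS}, a class $\kappa(\bn')^s$ with $\nu$ factors vanishes at each of them, so it lies in $\Sel^s(1)$. Let $\bl\mid\bn$. The space $\Sel^{-s}(\bn/\bl)$ is a line; choose $\bl'$ at which this line and $\kappa(\bn)^s$ are non-zero. Then $\kappa(\bn\bl')^{-s}\neq0$ and $\Sel^{-s}(\bn\bl'/\bl)=0$. Hence $\kappa(\bn\bl')^{-s}$ is non-zero at $\bl$, and so is $\kappa(\bn\bl'/\bl)^s$. The $\nu$ classes obtained in this way map to a basis of the sum of the unramified lines at $\bn$. The kernel of this localization map on $\Sel^s(1)$ lies in $\Sel^s(\bn)$, so it is spanned by $\kappa(\bn)^s$.
\end{proof}

\section{Level raising}
\subsection{Shimura curves and Shimura sets}
Let $\m$ be the maximal ideal attached to $E[p]$ in the algebra of good Hecke operators. For a Shimura curve $X'$ with Jacobian $J$ put $H(X')=(T_pJ)_\m$. For the finite set $X'$ attached to a definite algebra put $H(X')=\ZZ_p[X']_\m$. All level groups contain the centre. As $p\ge5$, stabilizers have order prime to $p$, and we may always pass to a sufficiently small normal subgroup of index prime to $p$. Each $H(X')$ has a perfect pairing $\langle\ ,\ \rangle$ for which the Hecke operators are self-adjoint. As $\m$ is not Eisenstein, cusps and degrees of divisors can be ignored.

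We use four known results. In the first three, $X'$ is a curve and $H=H(X')$.

\smallskip
\noindent{\bf Ihara's lemma} (\cite{Rib84}, \cite{MS}). If $q$ is a good prime, the degeneracy map $H^2\to H(X'_0(q))$ is injective modulo $p$. The theorem of \cite{MS} needs the residual image to contain $\SL_2(\FF_p)$, and no condition at $p$.

\smallskip
\noindent{\bf Monodromy} (\cite{Rib90}, Sections 2--4; \cite{Nek12}, Section 1). Suppose that at $q\neq p$ the curve has (i) level $\Gamma_0(q)$, or (ii) maximal level in a division algebra. Then $J$ is semistable at $q$; let $Y$ be the $\m$-part of its character group. There is a surjection $H\to Y$ whose transpose $Y^\vee\to H$ is the inclusion of the toric part. For a generator $\sigma$ of tame inertia, $\sigma-1$ is the composite $H\to Y\to Y^\vee\to H$, where the middle map is the monodromy pairing. The element $\Fr_q^2$ acts by $1$ on $Y$ and by $q^2$ on the toric part.

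Let $X''$ be the Shimura set obtained by switching the invariants at $q$ and $\infty$, with maximal level at $q$. In case (i), $X''$ is the set of supersingular points and $Y=H(X'')=Y^\vee$. In case (ii), $0\to Y^\vee\to H\to Y\to0$ is exact, the dual graph has vertices $X''\sqcup X''$ and edges $X_0''(q)$, and $Y$ is the kernel of $H(X''_0(q))\to H(X'')^2$. In both cases the monodromy pairing is induced by $\langle\ ,\ \rangle$.

\smallskip
\noindent{\bf Carayol's theorem} (\cite{Car}). Over a Hecke algebra $\TT$ localized at $\m$ there is a free Galois module $\mathcal T$ of rank two with traces $T_\ell$, and lifts of $E[p]$ are determined by their traces. If $\TT$ is the Hecke algebra of $H$, then $H\cong\mathcal T\otimes_\TT M$ for a $\TT$-module $M$.

\smallskip
\noindent{\bf Liu's theorem} (\cite{Liu}). Let $L$ be a finite extension of the completion of $\QQ_p^{\rm ur}$, and let $A$ be a $\ZZ_p[G_L]$-lattice. If every $A/p^k$ is a quotient of a lattice in a semistable representation with Hodge-Tate weights in $\{0,1\}$, then $A\otimes\QQ_p$ is semistable.

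\smallskip
All newforms below have bounded conductor at the primes of $S$. They therefore have finitely many inertial types there, and they all become semistable over a single field $L$.

\subsection{Reciprocity laws}
Fix $k$. Let $Q$ be a product of distinct inert primes $q\notin S$ with $q^2\not\equiv1\bmod p$ and $a_q\equiv\eps_q(q+1)\bmod p^k$, where $\eps_q=\pm1$. We call $Q$ even or odd according to its number of factors. Switch the invariants of $B$ at the primes of $Q$, and at $\infty$ if $Q$ is odd. Keeping the level $U$ away from $Q$ and taking maximal level at $Q$, we get a curve or a finite set $X_Q$. It carries points $x_n$ defined by the same ideles $b_n$, on which the ideles of $K$ act. Put $H_Q=H(X_Q)$.

An \emph{eigenform of level} $Q$ is a surjection $\varphi:H_Q\to T/p^k$ of Galois modules if $Q$ is even, or a surjection $\varphi:H_Q\to\ZZ/p^k$ if $Q$ is odd, such that $\varphi T_\ell=a_\ell\varphi$ for $\ell\notin S$, $\ell\nmid Q$. Let $n$ have depth $k$. For even $Q$, the image under $\varphi$ of the Kummer class of $D_nx_n$ descends to a class $c(\varphi,n)\in H^1(K,T/p^k)$. For odd $Q$ we put $\theta(\varphi,n)=\varphi(D_nx_n)$.

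\begin{lemma}\label{lem:local}
Let $Q$ be even. The class $c(\varphi,n)$ is unramified outside $S$ and $Qn$, and lies in the ramified part at the primes of $Qn$. If $n\ell$ has depth $k$, and $\sigma$ is a lift of $\sigma_\ell$ to the inertia group at $\ell$, then
\begin{equation}\label{eq:fs}
c(\varphi,n\ell)(\sigma)=\Fr_\ell\cdot c(\varphi,n)(\Fr_\ell^2).
\end{equation}
\end{lemma}
\begin{proof}
The first claim follows from good reduction. A prime $q\mid Q$ splits completely in $K_n/K$, and by $q$-adic uniformization the Kummer classes at $q$ come from the toric part. At $\ell\mid n$, the reduction of $D_nx_n$ is divisible by $\ell(\ell+1)/2$. So the class dies over the completion of $K_n$, and this characterizes the ramified (or transverse) part.

For \eqref{eq:fs} we compute with cocycles, as in \cite{Nek07}. Let $y,y'$ be Kummer cocycles of $D_nx_n$ and $D_nx_{n\ell}$, with values in $H_Q$. By the norm relation there is $b\in H_Q$ such that
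\[
\sum_{j=0}^\ell(\sigma^jy')(\tau)-T_\ell\, y(\tau)=(\tau-1)b\qquad(\tau\in G_{K_{n\ell}}).
\]
The identity $(\sigma-1)\sum j\sigma^j=\ell+1-\sum\sigma^j$ holds on $y'$, and gives $c(\varphi,n\ell)(\sigma)=-\varphi(b)$.

Put $F=\Fr_\ell^2$. By the Eichler-Shimura congruence $x_{n\ell}$ reduces to $\Fr_\ell x_n$ at every prime over $\ell$. Hence $y'(F)=\Fr_\ell\, y(F)+(F-1)b'$ for some $b'$. Also $(\ell+1)\Fr_\ell-T_\ell=\ell\Fr_\ell^{-1}(F-1)$, and $F-1$ is injective on $H_Q$. Taking $\tau=F$ we find $b=\ell\Fr_\ell^{-1}y(F)+(\ell+1)b'$. This gives \eqref{eq:fs}, since $\ell=-1$ and $F=1$ on $T/p^k$.
\end{proof}

The following are the laws of \cite{BD}, arranged so that no multiplicity one statement is needed.

\begin{prop}\label{prop:rec}
Let $\varphi$ be an eigenform of level $Q$, and let $q\nmid Q$ be a further prime as above. There is an eigenform $\varphi'$ of level $Qq$ such that, for all $n$,
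\[
\loc_qc(\varphi,n)=\theta(\varphi',n)\quad(Q\text{ even}),\qquad \loc_qc(\varphi',n)=\theta(\varphi,n)\quad(Q\text{ odd}).
\]
Here the unramified, respectively ramified, part at $q$ is identified with $\ZZ/p^k$. The same holds modulo $p^{k'}$ for $n$ of depth $k'\le k$.
\end{prop}
\begin{proof}
The reduction of CM points for arbitrary level is described in \cite{Nek12}, Section 1. We identify the two algebras away from $q$ compatibly with $K$. Then $x_n$ and its conjugates reduce to the corresponding points of the Shimura set, viewed as supersingular points if $Q$ is even, and as vertices in one fixed copy of $X_Q$ if $Q$ is odd.

For even $Q$, let $\varphi'$ be the composite
\[
H_{Qq}\to (J(\FF_{q^2})\otimes\ZZ_p)_\m=H_Q/(\Fr_q^2-1)\xrightarrow{\varphi}T/(p^k,\Fr_q^2-1)\cong\ZZ/p^k.
\]
We only need the first map to be onto. This is Ribet's consequence of Ihara's lemma (see \cite{LT}, Proposition 4.8). Indeed, a character of order $p$ of the cokernel gives an \'etale cover $\xi$ of the reduction of $X_Q$ in which the supersingular points split. Then $\xi$ and its Frobenius pull-back have the same image under the two degeneracy maps, which Ihara's lemma forbids.

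For odd $Q$, we are in case (ii) for $X_{Qq}$. The component group $Y^\vee/Y$ is the cokernel of the Laplacian $\left(\begin{smallmatrix}q+1&-T_q\\-T_q&q+1\end{smallmatrix}\right)$ on $H_Q^2$. So $(\varphi,\eps_q\varphi)$ defines a surjection $\psi:Y^\vee\to\ZZ/p^k$. Write $H_{Qq}=\mathcal T\otimes M$. As $q^2\not\equiv1$, the element $\Fr_q^2$ splits $\mathcal T$ into two lines, and this identifies $Y^\vee$ with $M$. Put $\varphi'=1\otimes\psi$, with values in $\mathcal T\otimes\ZZ/p^k\cong T/p^k$. The value on inertia of the Kummer class of a point lifts its image in the component group, which gives the formula.
\end{proof}

From now on fix $\bQ=(Q_i)$ as in Proposition~\ref{prop:Q}, and put $\bQ_j=\bq_1\cdots\bq_j$. The map $H(X)\to T$ induced by $\Phi$ is a power of $p$ times a surjection. Starting from that surjection, Proposition~\ref{prop:rec} gives eigenforms $\varphi_{j,i}$ modulo $p^{k_i}$ for $0\le j\le m$, with $k_i\to\infty$. In the limit we get classes $\kappa_j(\bn)^\pm$ for even $j$, split according to complex conjugation, and numbers $\theta_j(\bn)\in\ZZ_p$ for odd $j$.

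\begin{prop}\label{prop:induction}
Each $\kappa_j$ is a Kolyvagin system for $\bQ_j$. Moreover $\kappa_0\neq0$ if and only if $\theta_m(1)\neq0$.
\end{prop}
\begin{proof}
Complex conjugation inverts $\sigma_\ell$, so \eqref{eq:fs} gives \eqref{eq:KS}. By Lemma~\ref{lem:local} and \eqref{eq:pure}, only the condition at $p$ remains. Since $K_n/K$ is unramified at $p$, we may assume that $L$ contains all the $K_n$. Over $L$, the extension of $\ZZ/p^k$ by $T/p^k$ given by $c(\varphi,n)$ is a quotient of the Kummer extension of a point on a semistable Jacobian. By Liu's theorem the limit extension is de Rham, and \eqref{eq:pure} applies.

Let $j$ be even, and let $\bq$ be $\bq_j$ or $\bq_{j+1}$. If $\loc_\bq\kappa_j$ is identically zero, then $\kappa_j$ is also a Kolyvagin system for $\bQ_{j-1}$ or $\bQ_{j+1}$. The total Selmer dimension there is even, so $\kappa_j=0$ by Proposition~\ref{prop:kol}. Hence $\kappa_j\neq0$ if and only if $\theta_{j\pm1}\neq0$, and so $\kappa_0\ne0$ if and only if $\kappa_{m-1}\ne0$.

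Finally, $\Sel^+(\bQ_{m-1})\oplus\Sel^-(\bQ_{m-1})$ is a line on which $\loc_{\bq_m}$ is injective. By Proposition~\ref{prop:kol}, $\kappa_{m-1}\ne0$ if and only if $\kappa_{m-1}(1)\ne0$, that is, $\theta_m(1)\neq0$.
\end{proof}

\begin{lemma}\label{lem:deep}
Kolyvagin's conjecture holds if and only if $\kappa_0\neq0$.
\end{lemma}
\begin{proof}
One direction is clear. For the other we use Kolyvagin's exchange of primes. First, $c_k(n)$ satisfies the Kummer condition at each $w\nmid n$. As $K_n/K$ is unramified at $w$, this can fail only if $p$ divides both the local degree and the order of the component group of $E$. Then $w$ is split in $K$ and divides $N$ exactly once. The component group of the Jacobian at such a prime vanishes at $\m$. So the points $P_n$ and their conjugates lie in the identity component after tensoring with $\ZZ_p$, and the proof of Proposition 6.2 in \cite{Gro} applies.

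Take $k$ minimal such that some $c_k(n)$ is non-zero. Then all the classes $c_k(\cdot)$ lie in the subgroup $H^1(K,E[p])$. Let $c_k(n)^s\neq0$ and $\ell_0\mid n$. By duality there is a non-zero $y\in H^1(K,E[p])^{-s}$ which satisfies the Kummer condition outside $n$ and is transverse at $n/\ell_0$. By Chebotarev's theorem there are primes $\ell$ of arbitrarily large depth at which $y$ and $c_k(n)^s$ are non-zero. The local pairings of $y$ with $c_k(n\ell)^{-s}$ vanish outside $\ell\ell_0$, and the one at $\ell$ does not, by \eqref{eq:fs}. So $c_k(n\ell)$ is non-zero at $\ell_0$, and $c_k(n\ell/\ell_0)\neq0$. Replacing each prime of $n$ in this way produces a non-zero patched class.
\end{proof}

\subsection{Lifting to newforms}
Let $\Sigma_i$ consist of $S$ and the primes of $Q_i$. Fix a multiple $N'$ of $N$, supported on $S$, such that the newforms occurring in $H_{Q_i}$ have level dividing $N'Q_i$. Let $\TT_i$ be the $\ZZ_p$-algebra generated by the $T_\ell$, $\ell\notin\Sigma_i$, on the forms in $S_2(\Gamma_0(N'Q_i))$ that are new at $Q_i$, localized at $\m$. It is finite, flat and reduced. The form $\varphi_{m,i}$ gives a homomorphism $\lambda_i:\TT_i\to\ZZ/p^{k_i}$. We often omit the index $i$, and we allow ourselves to decrease $k=k_i$ by a constant.

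\begin{prop}\label{prop:lift}
For almost all $i$ there is a newform $g=g_i$, given by a homomorphism $\TT_i\to\ZZ_p$, such that:
\begin{enumerate}
\item $T_g/p^k\cong T/p^k$.
\item Some $e\in\TT_i$ equals the projector onto $g$ times a scalar of valuation $O(1)$.
\item The level of $g$ is $NQ_i$. For a fixed Dirichlet character $\psi$ and $w\in S$, the Euler factor of $g\otimes\psi$ at $w$ tends to that of $f\otimes\psi$. In particular its central value has valuation $O(1)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $k'\le k$. A derivation $\TT\to\ZZ/p^{k'}$ along $\lambda$ gives a first order deformation of $T/p^{k'}$, hence a class with adjoint coefficients. The class is non-zero modulo $p$ if the derivation is, because traces generate $\TT$. Thus $\TT=\ZZ_p[[X_1,\dots,X_d]]/I$ with $d$ bounded, and we may assume $\lambda(X_j)=0$.

At $q\mid Q$, in a basis of eigenvectors for Frobenius, $\mathcal T$ is triangular with constant diagonal characters. So the class lies in the ramified part. At $p$, the deformation is a quotient of $\mathcal T\oplus\mathcal T$. By Liu's theorem and \eqref{eq:pure}, a sequence of derivations with $k'\to\infty$ therefore gives an element of $\Sel(\bQ,\ad)=0$.

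It follows that the gradients $\nabla F(0)$, for $F\in I$, span a sublattice of $\ZZ_p^d$ of bounded index. Otherwise some primitive vector would be orthogonal to them modulo $p^{k'}$, with $k'\to\infty$, and would give a derivation that is non-zero modulo $p$. Choose $F_1,\dots,F_d\in I$ whose Jacobian at $0$ has valuation at most $C$. Since $F_j(0)\equiv0\bmod p^k$, Hensel's lemma gives a common zero $x\equiv0\bmod p^{k-C}$.

Write $F_j=\sum_l a_{jl}(X_l-x_l)$ and $e=\det(a_{jl})$. Then $v(e(x))\le C$, and $e\,(X_l-x_l)=0$ in $\TT$. Also $e\neq0$ in $\TT$, because $\lambda(e)\ne0$. For $F\in I$ we get $F(x)e=0$ in the torsion free ring $\TT$, so $F(x)=0$. Thus $x$ defines a newform satisfying (1) and (2).

For (3), the traces of the Weil-Deligne representation of $g_i$ at $w$ tend to those of $f$, and vanishing of the monodromy operator passes to the limit. For $w\neq p$ this follows from (1) and the finiteness of the set of inertial types. For $w=p$ it holds because these representations form a family over the generic fibre of a potentially semistable deformation ring (\cite{Kis}, Theorems 2.5.5 and 2.7.6). There are finitely many special representations with trivial central character, and their traces distinguish them among generic representations. Hence either $g_i$ and $f$ have the same special component at $w$ for almost all $i$, or neither is special and they have the same inertial type and converging traces. Both claims follow.
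\end{proof}

\section{Central values}
Write $H(M)=H(X_0(M))$, identified with $H^1(X_0(M),\ZZ_p)_\m$. For $h=f$ or $g$, take for $T_h$ the $h$-eigenlattice in $H(N)$ or $H(NQ)$. Let $\gamma_h^\pm$ generate its eigenlines for complex conjugation, and define periods by
\[
\omega_h=2\pi\sqrt{-1}\,h(z)\,dz=\Omega_h^+\gamma_h^++\Omega_h^-\gamma_h^-.
\]
For $q\mid Q$, let $t_q$ be the largest $t$ such that $T_g/p^t$ is unramified at $q$. In the formulas of this section both sides may be infinite.

\subsection{Waldspurger's formula}
The $g$-eigenspace of $H_Q$ is non-zero, and its vectors are fixed by $K_w^\times$ at every non-split $w\mid NQ$. As $g$ has level $NQ$, it follows that our definite algebra is the Tunnell-Saito algebra of $(g,K)$, and that this eigenspace is the test line of \cite{CST}. Let $\xi$ generate it over $\ZZ_p$, and put $\Theta_i=\langle D_1x_1,\xi\rangle$.

\begin{prop}\label{prop:wald}
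We have $\theta_m(1)\neq0$ if and only if $v(\Theta_i)=O(1)$. Moreover
\[
v\left(\frac{L(g/K,1)}{\Omega_g^+\Omega_g^-}\right)=2v(\Theta_i)+\sum_{q\mid Q}t_q+O(1).
\]
\end{prop}
\begin{proof}
For $y\in H_Q$ we have $ey=e(g)\langle y,\xi\rangle\xi/\langle\xi,\xi\rangle$. The pairing is perfect, so $v(\langle\xi,\xi\rangle)=O(1)$. Applying the surjection $\varphi_{m,i}$ to this identity shows that $\varphi_{m,i}$ is a unit multiple of $\langle\cdot,\xi\rangle$ modulo $p^{k-C}$. This proves the first claim.

Let $(g,g)$ be the integral of $|g|^2dx\,dy$ over $X_0(NQ)$. By Theorem 1.8 of \cite{CST}, $L(g/K,1)/\pi^2(g,g)$ equals $\Theta_i^2/\langle\xi,\xi\rangle$, up to Euler factors at primes of $S$ and a constant depending only on $K$, $N$ and $U$. These have valuation $O(1)$. By Riemann's bilinear relation, $\pi^2(g,g)/\Omega_g^+\Omega_g^-$ is a constant times $\langle\gamma_g^+,\gamma_g^-\rangle$. So it remains to show that the last number has valuation $\sum t_q+O(1)$. We follow Ribet and Takahashi \cite{RT}.

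For $D\mid Q$, consider the $g$-eigenlattice in the module of discriminant $D$ and Eichler level $NQ/D$. Let $\delta(D)$ be the valuation of the pairing of its generator with itself in the definite case, and of its two basis vectors in the indefinite case. Then $\delta(1)=v(\langle\gamma_g^+,\gamma_g^-\rangle)$, and $\delta(Q)=O(1)$ by the argument with $e$. We claim that $\delta(D)=\delta(Dq)+t_q$.

One of $D$, $Dq$ gives a curve, with module $H$ and character group $Y$ at $q$. The other gives a definite module, containing $Y$ as a saturated submodule. Call the two invariants $\delta_{\rm ind}$ and $\delta_{\rm def}$. Choose a basis $y_1,y_2$ of $H[g]$ with $y_1\in Y^\vee$ and $(\sigma-1)y_2=p^{t_q}y_1$. The image of $y_2$ in $Y$ is $p^b$ times a generator of $Y[g]$, for some $b$. Computing $\langle y_2,(\sigma-1)y_2\rangle$ in two ways gives
\[
2b+\delta_{\rm def}=t_q+\delta_{\rm ind}.
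\]
In case (i) we have $Y=Y^\vee$, so $b=t_q$. In case (ii) the element $\Fr_q^2$ splits $H\to Y$ as a map of Hecke modules, so $b=0$. Both cases give the claim.
\end{proof}

\subsection{Congruences between Kato's classes}
For $d\mid Q$ let $\pi_d:X_0(NQ)\to X_0(N)$ be the degeneracy map, and put $\iota=\sum_{d\mid Q}\big(\prod_{q\mid d}-\eps_q\big)\pi_d^*$.

\begin{lemma}\label{lem:old}
For a suitable isomorphism $T_g/p^k\cong T_f/p^k$, the inclusion $T_g\subset H(NQ)$ is congruent modulo $p^k$ to $\iota:T_f\to H(NQ)$.
\end{lemma}
\begin{proof}
This is Mazur's principle. Let $q\mid Q'\mid Q$ and $H=H(NQ')$, and let $j:T/p^k\to H/p^k$ be Galois equivariant. Its image is unramified at $q$. Since $Y=Y^\vee$ is saturated in $H$, the image lies in $H^I/p^k$, where $H^I=\ker(H\to Y)$. Consider the summand of $H^I$ on which $\Fr_q^2$ is unipotent modulo $p$. It does not meet the toric part, so it is $q$-old after inverting $p$, and hence $q$-old by Ihara's lemma. The corresponding line of $T/p^k$ generates $T/p^k$ as a Galois module. So $j$ factors, uniquely, through $(H(NQ'/q)/p^k)^2$.

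By induction, the inclusion of $T_g$ is congruent to $\sum\pi_d^*j_d$ for unique equivariant maps $j_d:T\to H(N)/p^k$. The Atkin-Lehner involution at $q$ acts on $g$ by $-\eps_q$, so $j_{dq}=-\eps_qj_d$. The obstruction to lifting $j_1$ to $H(N)$ lies in the torsion of $H^1(G_{\QQ,S},\Hom(T,H(N)))$, a fixed finite group. As $j_1\not\equiv0\bmod p$, it is a unit multiple of the inclusion of $T_f$ modulo $p^{k-C}$.
\end{proof}

Transposing, we get Hecke equivariant surjections $\mathrm{pr}_h:H(NQ)\to T_h$, for $h=f,g$, which are congruent modulo $p^k$.

Fix a sign $s$ and put $A_h=T_h\otimes\eta^s$. Choose integers $c_i\equiv1\bmod 6pd_KNQ_i$ with $p$-adic limit different from $1$. Manin symbols generate $H(NQ)$, so we can choose one whose image under $\mathrm{pr}_g$, and hence under $\mathrm{pr}_f$, has unit coordinate on $\gamma_h^s$. To this symbol and to $c=d=c_i$, Kato attaches an integral Euler system in the cohomology of $Y_1(NQ)$, with the Euler factors at $\Sigma_i$ removed (\cite{Kat}, (8.1.2) and Proposition 8.10). We push it to $H(NQ)$, apply $\mathrm{pr}_h$ and twist by $\eta^s$. This gives Euler systems for $A_f$ and $A_g$ which are \emph{congruent modulo} $p^k$.

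Let $z_h\in\mathbf H^1$ be their bottom classes. Let $\chi$ be a character of $\Gamma$ of finite order, and let $F$ be the completion at $p$ of the field it cuts out. Theorems 5.6 and 9.7 of \cite{Kat} give
\begin{equation}\label{eq:erl}
\sum_{\tau\in\Gal(F/\QQ_p)}\chi(\tau)\exp^*(\tau z_h)=\mu_i(\chi)\,\frac{L_{\Sigma_i}(h\otimes\eta^s,\chi,1)}{\Omega_h^s}\,\omega_h,
\end{equation}
up to a fixed constant and a unit independent of $\chi$. Here $\mu_i\in\Lambda$ is a product of two factors $c_i^2-c_i\sigma_{c_i}^{\pm1}$, where $\sigma_c$ is the image of $c$ in $\Gamma$. The $\mu_i$ tend to an element $\mu\in\Lambda$ which vanishes at no character of finite order.

By Section~\ref{sec:kato}, for a fixed normalization of $u_{E^s}$ we have
\begin{equation}\label{eq:u}
u(z_f)\in\Lambda^\times\mu_i\,u_{E^s},\qquad u(z_g)\in\Lambda[1/p]^\times\mu_i\,u_{g\otimes\eta^s}.
\end{equation}
Both elements lie in $\Lambda$. Indeed they lie in $\Lambda[1/p]$, and the divisibility at the prime $(p)$ is the Euler system bound of \cite{Rub}, Theorem II.3.3. Let $u^s\in\Lambda$ be the limit of the $u(z_{g_i})$.

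Let $\alpha:\Gamma\to1+p\ZZ_p$ be a character, $A=A_h\otimes\alpha$ and $A^*=\Hom(A,\mu_{p^\infty})$. Let $\mathcal S(A^*)$ be the group of classes in $H^1(G_{\QQ,\Sigma_i},A^*)$ that are trivial at all primes of $\Sigma_i$. Let $\ind z_h(\alpha)$ be the exponent of the largest power of $p$ dividing the image of $z_h$ in $H^1(G_{\QQ,\Sigma_i},A)$. If $\mathfrak p\subset\Lambda$ is the prime of $\alpha$, this group is an extension of $\mathbf H^2[\mathfrak p]$ by $\mathbf H^1/\mathfrak p$, and $H^2(G_{\QQ,\Sigma_i},A)=\mathbf H^2/\mathfrak p$. With Poitou-Tate duality this gives
\begin{equation}\label{eq:descent}
\ind z_h(\alpha)=v\big(u(z_h)(\alpha)\big)+\len\mathcal S(A^*)+\sum_{w\in\Sigma_i}\len H^0(\QQ_w,A^*),
\end{equation}
whenever the lengths are finite.

\begin{prop}\label{prop:transfer}
For every $\alpha$, including $\one$, we have $v(u^s(\alpha))=v(\mu(\alpha)u_{E^s}(\alpha))$.
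\end{prop}
\begin{proof}
By continuity we may exclude countably many $\alpha$. So assume that $\alpha\neq\one$ and $\mu(\alpha)u_{E^s}(\alpha)\ne0$. Assume also, for all $i$ and both $h$, that the terms of \eqref{eq:descent} are finite, that $A$ has no local invariants at $\Sigma_i$, and that no Frobenius outside $\Sigma_i$ has a root of unity as an eigenvalue on $A$.

The canonical Selmer structure of \cite{MR} on $A$ then has core rank one and dual Selmer group $\mathcal S(A^*)$. Their hypotheses hold because $p\geq5$ and the Galois image contains $\SL_2(\ZZ_p)$. By Section 5.2 of \cite{MR}, the Kolyvagin systems for $A$, in their sense, form a free $\ZZ_p$-module of rank one. A generator is non-zero modulo $p$ on primes of any given depth, and its first class has index $\len\mathcal S(A^*)$. By their Theorem 3.2.4, our Euler system gives $p^{\partial_h}$ times a generator, and \eqref{eq:descent} becomes
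\[
\partial_h=v\big(u(z_h)(\alpha)\big)+\sum_{w\in\Sigma_i}\len H^0(\QQ_w,A^*).
\]

For $h=f$ every term on the right is $O(1)$, with $\alpha$ fixed. At $q\mid Q$ this holds because the limit $a$ of $q_i$ is not a root of unity, so that $\alpha(a)\neq1$. Hence $\partial_f$ and the local lengths are less than $k$ for almost all $i$. A local length less than $k$ is determined by $A/p^k$. Likewise $\partial_h$, if less than $k$, is determined by the Kolyvagin system modulo $p^k$, whose order is $p^{k-\partial_h}$. That system depends only on the Euler system modulo $p^k$. So all these numbers are the same for $f$ and $g$, and $v(u(z_g)(\alpha))=v(u(z_f)(\alpha))$ for almost all $i$. Now use \eqref{eq:u}.
\end{proof}

\subsection{The value at the trivial character}
\begin{prop}\label{prop:Lvalue}
We have
\[
v\left(\frac{L(g\otimes\eta^s,1)}{\Omega_g^s}\right)=v\big(u(z_g)(\one)\big)+\sum_{q\mid Q,\ \eps_q=s}t_q+O(1).
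\]
\end{prop}
\begin{proof}
Put $A=A_{g_i}$. We first evaluate \eqref{eq:descent} at $\alpha=\one$. The local terms at $S$ are bounded, since $E^s(\QQ_w)$ has finite torsion. The term at $q\mid Q$ is $t_q$ if $\eps_q=s$, and $0$ otherwise. The group $H^1(\QQ_q,A)$ is finite and comes from the toric line, so it maps to the ramified part modulo $p^k$.

If $\mathcal S(A^*)$ had unbounded exponent, it would therefore give a non-zero element of $\Sel^s(\bQ)=0$. Its $p$-rank is bounded too, so its length is $O(1)$. Thus $H^1(G_{\QQ,\Sigma_i},A)$ is free of rank one, with a generator $y_i$, and $\ind z_g(\one)$ equals the right hand side of the statement. By \eqref{eq:erl} it remains to prove
\begin{equation}\label{eq:exp}
v(\exp^*(y_i)/\omega_g)=O(1),
\end{equation}
because the Euler factors at $S$ have valuation $O(1)$, and those at $Q$ are the units $1\pm q^{-1}$. The limit $y$ of the $y_i$ is non-zero and satisfies the conditions defining $\Sel^s(\bQ)$ away from $p$. As that group vanishes, $\exp^*(y)\neq0$.

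Let $\beta_i$ generate the $\ZZ_p$-module $\Hom_{G_{\QQ_p}}(A,\Om_{\CC_p})$, which has rank one, and let $\beta$ be its analogue for $T^s$. For $F/\QQ_p$ finite, $\beta_i$ induces a map $H^1(F,A)\to H^1(F,\CC_p)=F\cdot\log\chi_{\rm cyc}\cong F$. By Kato's description of the dual exponential (\cite{Kat93}, II.1.2), this map is $b_i\exp^*/\omega_g$, for a non-zero scalar $b_i$ independent of $F$.

By Tate's theorem, $H^1(\QQ_p,\Hom(T^s,\CC_p))$ has finite dimension. The open mapping theorem then shows that the torsion of $H^1(\QQ_p,\Hom(T^s,\Om_{\CC_p}))$ has finite exponent. So, after scaling by units, $\beta_i\equiv\beta\bmod p^{k-C}$. In the same way, the image of $H^1(F,\Om_{\CC_p})$ in $F$ is bounded. Hence, if classes $y_i'\in H^1(F,A)$ tend to $y'\in H^1(F,T^s)$, then $\beta_i(y_i')\to\beta(y')$. Applied to $y_i$, this reduces \eqref{eq:exp} to $v(b_i)=O(1)$.

To bound $b_i$ we use another character. By Rohrlich's theorem (\cite{Kat}, Theorem 13.5), we can fix $\chi$ of finite order on $\Gamma$ with $L(E^s,\chi,1)\neq0$, and with $\chi(a)\neq1$ for the limits $a$ of the ultraprimes of $\bQ$. Put $\psi=\eta^s\chi$. Evaluating Lemma~\ref{lem:old} on the modular symbol attached to $\psi$ gives, up to a unit,
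\[
\frac{L(g,\psi,1)}{\Omega_g^s}\equiv\prod_{q\mid Q}(1-\eps_q\psi(q))\,\frac{L(f,\psi,1)}{\Omega_f^s}\pmod{p^{k-C}}.
\]
The product has a non-zero limit, and so do the twisted Euler factors of $f$ and $g$ at $\Sigma_i$. So the coefficient of $\omega_h$ in \eqref{eq:erl} has valuation $O(1)$ for both $h=f$ and $h=g$.

The classes $z_f$ and $z_g$ have the same limit in $H^1(F,T^s)$. By the case $h=f$, the $\chi$-component of $\beta_i(z_g)$ therefore has a non-zero limit. By the case $h=g$, its valuation is $v(b_i)+O(1)$. Hence $v(b_i)=O(1)$.
\end{proof}

\section{Proof of the theorems}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $z_g^s$ for the class $z_g$ attached to the sign $s$. Add the formulas of Proposition~\ref{prop:Lvalue} for the two signs, and compare with Proposition~\ref{prop:wald}. The numbers $t_q$ cancel, and we get
\[
2v(\Theta_i)=v\big(u(z_g^+)(\one)\big)+v\big(u(z_g^-)(\one)\big)+O(1).
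\]
By Lemma~\ref{lem:deep} and Propositions~\ref{prop:induction} and~\ref{prop:wald}, the left side is bounded exactly when Kolyvagin's conjecture holds. The two valuations on the right are non-negative, so their sum is bounded exactly when $u^+(\one)u^-(\one)\neq0$. By Proposition~\ref{prop:transfer} this is condition (2). The last assertions are Proposition~\ref{prop:kol} applied to $\kappa_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cases}]
In case (b), Theorem 1.7 of \cite{FW} gives Kato's main conjecture for $E^+$ and $E^-$ under the stated hypotheses.

In case (a) both curves have good reduction at $p$. Suppose that it is ordinary. Theorem 1.1.2 of \cite{BCS} gives Mazur's main conjecture in $\Lambda[1/p]$ for a good ordinary prime $p>3$ with $E^s[p]$ irreducible. By Section 17.13 of \cite{Kat}, this says that $u_{E^s}$ is a unit of $\Lambda[1/p]$.

Suppose that it is supersingular. We use the main theorem of \cite{Wan} in weight two (see also \cite{FW,CLW}). Together with Kato's divisibility, it says that $u_h$ is a unit of $\Lambda[1/p]$ for $h$ as in Section~\ref{sec:kato}, provided that $p$ does not divide the level, $a_p(h)$ is not a unit, and some prime $q$ dividing the level exactly once has $a_q(h)=-1$. The curve $E^s$ need not have such a prime. But $g_i\otimes\eta^s$ does, because both signs occur in $\bQ$, and it satisfies the other conditions by Proposition~\ref{prop:lift}.

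By \eqref{eq:u}, each $u(z_{g_i})$ is then $\mu_i$ times a power of $p$ times a unit of $\Lambda$. The limit $u^s$ is non-zero by Proposition~\ref{prop:transfer}, so it is $\mu$ times a power of $p$ times a unit. Hence $u^s(\one)\neq0$, and the same proposition gives $u_{E^s}(\one)\neq0$.
\end{proof}

\section{Examples}
The curve 289a appears in the tables of \cite{KP}. It is a quadratic twist of a curve of conductor $17$ with no isogeny of odd prime degree, so its mod $p$ representation is onto for all $p\geq5$. Every $K$ in which $17$ is inert satisfies the Cartan-Heegner hypothesis. By Theorem~\ref{thm:cases}(a), the Heegner system coming from $X_{ns}(17)$ satisfies Kolyvagin's conjecture at every $p\ge5$ not dividing $17d_K$. Note that this curve has no prime of multiplicative reduction.

For an example where $p$ is the Cartan prime, let $E$ be the twist of 37a by $\QQ(\sqrt{-11})$. It has conductor $11^2\cdot37$ and surjective mod $11$ representation. The curve 37a has discriminant $37$, non-split reduction at $37$, and $a_{11}=-5\not\equiv\pm1\bmod 11$. Also $-11$ is a square modulo $37$. So Theorem~\ref{thm:cases}(b) applies at $p=11$ for every $K$ in which $11$ is inert and $37$ splits. For all these fields, the $11$-adic classes derived from the points of \cite{KP} do not all vanish, and $\max(r^+,r^-)=\nu+1$.

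\end{document}
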